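\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}

\begin{document}

\title[Insensitizing controls and disjoint sets]{Insensitizing controls, cascade systems and disjoint sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{insensitizing control, cascade system, observability inequality, propagation of smallness}
\subjclass[2020]{Primary: 93B07; Secondary: 93B05, 35K40, 35B60}

\begin{abstract}
We prove two observability inequalities for pairs of heat equations in which only one component is observed, on a set disjoint from the coupling region. They hold in dimension $n\ge2$, for all times and without any geometric control condition, when the coupling region has an edge, as every polyhedron does. The first one gives exact insensitizing controls, in the sense of J.-L. Lions, with disjoint control and observation regions. The second one gives the null controllability of cascade systems with disjoint control and coupling regions. We also show that Lions' problem has a negative answer for general disjoint sets: insensitizing controls may fail to exist when the observation region is a ball.
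\end{abstract}
\maketitle

\section{Introduction}\label{S:1}

Fix a time $T>0$, a bounded Lipschitz domain $\Omega\subset\R^n$, an open set $\OO\subset\Omega$ and a measurable set $\omega\subset\Omega$. Given a source $\xi$ and a control $h$ in $L^2(\Omega\times(0,T))$, let $u_\e$ solve
\begin{equation}\label{E:state}
\begin{cases}
\p_tu_\e-\Delta u_\e=\xi+\chi_\omega h, &\text{in }\Omega\times(0,T),\\
u_\e=0, &\text{on }\p\Omega\times(0,T),\\
u_\e(0)=\e f, &\text{in }\Omega,
\end{cases}
\end{equation}
where $\e f$ is an unknown error in the initial state. Following Lions \cite{Lions}, $h$ is called \emph{insensitizing} when
\begin{equation}\label{E:insens}
\frac{d}{d\e}\Big|_{\e=0}\int_{\OO\times(0,T)}u_\e^2\,dxdt=0,\quad\text{for all } f\in L^2(\Omega).
\end{equation}
A companion problem is to drive to zero, at time $T$, both components of the \emph{cascade system}
\begin{equation}\label{E:cascade}
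\begin{cases}
\s\p_tu_1-\Delta u_1=\chi_\DD h,\quad \p_tu_2-\Delta u_2=q\,u_1, &\text{in }\Omega\times(0,T),\\
u_1=u_2=0, &\text{on }\p\Omega\times(0,T),
\end{cases}
\end{equation}
with $\s>0$, $q\in L^\infty(\Omega)$ and $\DD\subset\Omega\times(0,T)$. Both problems are dual to estimating the solutions of
\begin{equation}\label{E:adjoint}
\begin{cases}
\p_tv-\Delta v=0,\quad \s\p_tw-\Delta w=q\,v, &\text{in }\Omega\times(0,T),\\
v=w=0, &\text{on }\p\Omega\times(0,T),
\end{cases}
\end{equation}
from the values of $w$ alone on the control region. They correspond respectively to
\begin{itemize}
\item the \emph{backward case}: $\s=-1$, $q=\chi_\OO$, $v(0)=f\in L^2(\Omega)$ and $w(T)=0$;
\item the \emph{forward case}: $\s>0$ and $v(0),w(0)\in L^2(\Omega)$.
\end{itemize}
For instance, the derivative in \eqref{E:insens} is $2\int_{\Omega\times(0,T)}u_0\,(-\p_tw-\Delta w)\,dxdt$, where $u_0$ is the solution with $\e=0$. Integrating by parts, $h$ is insensitizing if and only if
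\begin{equation}\label{E:duality}
\int_{\omega\times(0,T)}h\,w\,dxdt=-\int_{\Omega\times(0,T)}\xi\,w\,dxdt,\quad\text{for all } f\in L^2(\Omega).
\end{equation}

When $\omega$ is open, $\omega\cap\OO\neq\emptyset$ and $\p\Omega$ is smooth, approximately insensitizing controls were found in \cite{BodartFabre}, and de Teresa \cite{deTeresa} obtained exact ones for all $\xi$ with $e^{N/t}\xi\in L^2(\Omega\times(0,T))$. Similarly, \eqref{E:cascade} is null controllable from $\omega\times(0,T)$ when $q$ is bounded below by a positive constant on an open part of $\omega$ \cite{deTeresa,GBdT}. For analytic couplings and measurable control sets see \cite{EMZ}. In these works, $v$ is recovered on the control region from the second equation in \eqref{E:adjoint}.

That step is impossible when $q$ vanishes on the control region, and this disjoint case is a long-standing question (See \cite{deTeresa,deTeresaZuazua,survey}). For Lions' problem, approximately insensitizing controls do exist \cite{MOT,KdT}, but we know of no result giving exact ones. For \eqref{E:cascade} with $\s=1$ and $0\le q\not\equiv0$, null controllability has been derived from the wave equation. This covers $n=1$ \cite{RdT}, while for $n\ge2$ it requires that both $\omega$ and $\{q>0\}$ verify a geometric control condition \cite{AL,Alabau,DLL}. In one dimension, a coupling which changes sign may produce a positive minimal time or destroy controllability \cite{minimal,BoyerOlive}. One-dimensional results for systems can be transferred to cylinders by the method in \cite{BBGO}.

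Our aim is to solve the disjoint problems with no condition on rays, on the sign of $q$ or on a product structure. We find that the answer to Lions' problem depends on the \emph{local shape of $\p\OO$}. It is negative for some balls, and it is positive as soon as the part of $\p\OO$ that can be reached from $\omega$ has one edge.

\begin{definition}\label{D:edge}
Let $n\ge2$, $q\in L^\infty(\Omega)$ and let $G\subset\Omega$ be a connected open set where $q=0$. We say that $q$ \emph{has an edge facing} $G$ if there are $x_0\in\Omega$, an integer $k\ge1$ and real-analytic coordinates $y=(y_1,\dots,y_n)$ centered at $x_0$ with the following property. Near $x_0$, one of the two sets
\begin{equation}\label{E:sides}
\{y_2>(y_1^+)^k\},\qquad \{y_2<(y_1^+)^k\}
\end{equation}
is contained in $G$, and on the other one $q$ coincides with a function $a$, real-analytic in a full neighborhood of $x_0$, with $a(x_0)\neq0$. Here $y_1^+=\max\{y_1,0\}$.
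\end{definition}

The value $k=1$ describes a wedge of arbitrary angle, with flat or curved faces, and $k\ge2$ describes two analytic faces which meet tangentially. If $\OO\Subset\Omega$ is a Lipschitz polyhedron, then $\chi_\OO$ has an edge facing each component of $\Omega\setminus\overline\OO$ (See Lemma \ref{L:examples}, which contains other examples).

On $\Omega$ we only impose the Lebeau-Robbiano inequality \cite{LR}: \emph{for $0<R\le1$ there is $N=N(\Omega,R)$ such that
\begin{equation}\label{E:LR}
\|f\|_{L^2(\Omega)}\le Ne^{N\sqrt\lambda}\|f\|_{L^2(B_R(x))},
\end{equation}
whenever $B_{4R}(x)\subset\Omega$ and $f$ is a combination of Dirichlet eigenfunctions of $-\Delta$ with eigenvalues at most $\lambda$.} By \cite[Theorem 3]{AEWZ}, it holds in all bounded Lipschitz and locally star-shaped domains. These include $C^1$ domains, convex domains and Lipschitz polyhedra.

All data are real-valued. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the product in $L^2(\Omega)$, $e^{t\Delta}$ for the Dirichlet heat semigroup, $|\cdot|$ for Lebesgue measure, $\DD_t=\{x:(x,t)\in\DD\}$ and
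\[
\ell(t)=t^{-1}\log^2\left(e+t^{-1}\right),\quad t>0.
\]
The constants $N\ge1$ and $\theta\in(0,1)$ may change from line to line. The main results are the following.

\begin{theorem}\label{T:1}
Assume that $\Omega$ verifies \eqref{E:LR} and that $\chi_\OO$ has an edge facing $G$. Let $\omega\subset G$ have positive measure. Then, there is $N=N(\Omega,T,\OO,\omega)$ such that, in the backward case,
\begin{equation}\label{E:obs1}
\|v(t)\|+\|w(t)\|\le e^{N\ell(t)}\,\|w\|_{L^1(\omega\times(0,t))},\quad\text{when } 0<t\le T.
\end{equation}
Consequently, every source $\xi$ with $\int_0^Te^{N\ell(t)}\|\xi(t)\|\,dt<+\infty$ has a bounded insensitizing control.
\end{theorem}

\begin{theorem}\label{T:2}
Assume that $\Omega$ verifies \eqref{E:LR}, $\s>0$ and $q\in L^\infty(\Omega)$ has an edge facing $G$. Let $\DD\subset G\times(0,T)$ have positive measure. Then, there is $N=N(\Omega,T,\s,q,\DD)$ such that, in the forward case,
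\begin{equation}\label{E:obs2}
\|v(T)\|+\|w(T)\|\le N\int_\DD|w|\,dxdt.
\end{equation}
Consequently, \eqref{E:cascade} is null controllable at time $T$ with controls in $L^\infty(\DD)$.
\end{theorem}

\begin{theorem}\label{T:3}
Let $n\ge1$ and $\Omega=B_1$. There is a dense $G_\delta$ set $\mathcal R\subset(0,1)$ with the following property. If $R\in\mathcal R$, $\OO=B_R$, $\omega=\Omega\setminus\overline\OO$ and $0<t_1<T$, then some $\xi\in L^2(\Omega\times(0,T))$ vanishing for $t<t_1$ has no insensitizing control in $L^2(\omega\times(0,T))$.
\end{theorem}

By Theorem \ref{T:3}, the hypothesis $\omega\cap\OO\ne\emptyset$ cannot be dropped from de Teresa's theorem for general $\OO$, whatever decay is imposed on $\xi$ at $t=0$. By Theorem \ref{T:1}, it can be dropped for polyhedra, at the price of a logarithm in the weight. Among the piecewise analytic Lipschitz regions $\OO\Subset\Omega$ of the plane, only those with an analytic boundary component can fail, and some of these do. Two points are left undecided: whether the logarithm in $\ell$ is necessary, and whether \eqref{E:obs2} with $\s=1$ also holds for nonnegative couplings without edges.

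The scheme of proof is that of Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ}, which builds on \cite{Miller,PhungWang}. Propagation of smallness for analytic functions gives an interpolation inequality at a single time, and a telescoping series turns it into observability. The new step, Theorem \ref{T:edge}, propagates smallness \emph{from one component to the other}. We continue $w$ analytically through each of the two faces of the edge, and we recover the Taylor series of $v$ from the difference of the two continuations.

The principle that an edge cannot be invisible comes from inverse scattering \cite{BPS}. It was proved there by power series in \cite{ElschnerHu,LiHuYang}, and with stability estimates of logarithmic type in \cite{BlastenLiu}. Such estimates are too weak for the telescoping series, whereas Theorem \ref{T:edge} is of H\"older type up to a logarithm in the exponent. Solving a Goursat problem degree by degree, as we do in Section \ref{S:3}, is classical (See \cite{EbenfeltRender}). That the telescoping series tolerates logarithmic losses is known from \cite{DuyckaertsMiller}, and we select its times according to the measure of the observation set as in \cite{WangZhang}.

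Section \ref{S:2} derives \eqref{E:obs1} and \eqref{E:obs2} from Theorem \ref{T:edge}, which is proved in Section \ref{S:3}. Section \ref{S:4} contains the proof of Theorem \ref{T:3}. The controls are constructed in Section \ref{S:5}, and the Appendix provides examples of edges.

\section{Interior observability}\label{S:2}

In this section and the next, $q$ has an edge at $x_0$ facing $G$. We fix $\mu>0$ and a ball $B=B_R(x_1)$ with $R\le1$ and $B_{4R}(x_1)\subset G$. Constants may depend on $\Omega$, $T$, $\s$, $q$, $G$, $B$ and $\mu$. We assume \eqref{E:LR}, which is only used through the following result \cite[Theorem 6]{AEWZ}.

\begin{theorem}\label{T:AEWZ}
Let $B_{4\rho}(x)\subset\Omega$ and $0<\rho\le1$. There are $N$ and $\theta$, depending on $\Omega$, $\rho$ and $\mu$, such that
\[
\|e^{t\Delta}f\|\le\left(Ne^{N/t}\|e^{t\Delta}f\|_{L^1(\omega)}\right)^\theta\|f\|^{1-\theta},
\]
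when $t>0$, $f\in L^2(\Omega)$, $\omega\subset B_\rho(x)$ and $|\omega|\ge\mu$.
\end{theorem}

By Young's inequality, for each fixed $c>0$ it gives
\begin{equation}\label{E:additive}
\|e^{c\tau\Delta}f\|\le e^{NK}\|e^{c\tau\Delta}f\|_{L^1(\omega)}+e^{-K}\|f\|,\quad\text{when } K\ge\max\{2,1/\tau\}.
\end{equation}

The second tool concerns functions of $(x,s)\in\R^{n+1}$. The operator $\Delta$ always acts on $x$.

\begin{theorem}\label{T:edge}
Let $\s\in\R\setminus\{0\}$ and let $\mathcal U\subset\C^{n+1}$ be a polydisc centered at $(x_0,0)$ with $\mathcal U\cap\R^{n+1}\subset\Omega\times(-1,1)$. There are $N$ and $r>0$ with the following property. Let $W\in L^2(\Omega\times(-1,1))$ be harmonic in $G\times(-1,1)$ and let $V$ be holomorphic in $\mathcal U$. Assume that both are even in $s$ and real at real points, that
\begin{equation}\label{E:lifted}
\Delta W+\p_s^2W=-qV,\qquad \Delta V+\s^{-1}\p_s^2V=0,\qquad\text{in }\mathcal U\cap\R^{n+1},
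\end{equation}
and that $\|W\|_{L^2(\Omega\times(-1,1))}+\sup_{\mathcal U}|V|\le M$. Then,
\begin{equation}\label{E:edge}
\|V(\cdot,0)\|_{L^\infty(B_r(x_0))}\le D^{ND}\|W(\cdot,0)\|_{L^1(\omega)}+Ne^{-D}M,
\end{equation}
for all integers $D\ge2$ and all $\omega\subset B$ with $|\omega|\ge\mu$.
\end{theorem}

From now on $(v,w)$ solves \eqref{E:adjoint}, in either of the two cases, and
\[
H(t)=\|v(t)\|+\|w(t)\|.
\]

\begin{lemma}\label{L:time}
There is $N$ such that $H(t)\le NH(t')$, when $0\le t'\le t\le T$. Moreover,
\begin{equation}\label{E:time}
\|\p_t^jv(t)\|+\|\p_t^jw(t)\|\le Nj!\,\tau^{-j}H(t-\tau),
\end{equation}
when $j\ge0$ and $0<\tau\le\min\{t,T-t\}$.
\end{lemma}

\begin{proof}
The operators $e^{z\Delta}$ are contractions which depend holomorphically on $z$, for $\operatorname{Re}z>0$. Set $v(z)=e^{(z-t')\Delta}v(t')$. Duhamel's formula extends $w$ holomorphically to the strip $t'<\operatorname{Re}z<T$, by
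\[
w(z)=e^{(z-t')\Delta/\s}w(t')+\frac{z-t'}{\s}\int_0^1e^{(1-\rho)(z-t')\Delta/\s}\big[q\,v(t'+\rho(z-t'))\big]\,d\rho
\]
in the forward case, and by
\begin{equation}\label{E:backward}
w(z)=(T-z)\int_0^1e^{\rho(T-z)\Delta}\big[q\,v(z+\rho(T-z))\big]\,d\rho
\end{equation}
in the backward case. In both, $\|v(z)\|+\|w(z)\|\le NH(t')$ when $|\operatorname{Im}z|\le T$. This proves the first claim. For the second, take $t'=t-\tau$ and apply Cauchy's estimates in the disc $|z-t|<\tau$.
\end{proof}

\begin{theorem}\label{T:onetime}
There is $N$ such that
\begin{equation}\label{E:onetime}
H(t)\le K^{NK}\|w(t)\|_{L^1(\omega)}+e^{-K}H(t-\tau),
\end{equation}
when $\omega\subset B$, $|\omega|\ge\mu$, $0<\tau\le\min\{t,T-t\}$ and $K\ge\max\{2,1/\tau\}$.
\end{theorem}

\begin{proof}
Write $I=\|w(t)\|_{L^1(\omega)}$ and $H_0=H(t-\tau)$. Call a quantity $X$ \emph{observed} if there is $N$ with
\[
X\le K^{NK}I+e^{-K}H_0,\quad\text{for all } K\ge\max\{2,1/\tau\}.
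\]
Here $K$ can be replaced by any fixed multiple of $K$, at the cost of enlarging $N$. Hence, sums of observed quantities are observed. For the same reason, if $X$ is observed and
\begin{equation}\label{E:closure}
X'\le e^{NK}(X+I)+Ne^{-K}H_0,\quad\text{for all } K\ge\max\{2,1/\tau\},
\end{equation}
then $X'$ is observed.

Define
\[
V(x,s)=\sum_{j\ge0}\frac{(-\s s^2)^j}{(2j)!}\,\p_t^jv(x,t),\qquad W(x,s)=\sum_{j\ge0}\frac{(-\s s^2)^j}{(2j)!}\,\p_t^jw(x,t).
\]
By \eqref{E:time} and $j!/(2j)!\le1/j!$, both series converge in $L^2(\Omega)$, with norms at most $Ne^{|\s|s^2/\tau}H_0$. The identities
\[
\Delta\p_t^jv=\p_t^{j+1}v,\qquad \Delta\p_t^jw=\s\p_t^{j+1}w-q\,\p_t^jv
\]
show that the equations \eqref{E:lifted} hold in the sense of distributions in $\Omega\times\R$. In particular, $W$ is harmonic in $G\times\R$.

Let $\widetilde V$ be given by the series for $V$, with $\s$ replaced by $1$. It is harmonic in $\Omega\times\R$. Thus, it extends holomorphically to a fixed polydisc about $(x_0,0)$, where it is bounded by $Ne^{1/\tau}H_0$. Since $V(x,s)=\widetilde V(x,\sqrt\s\,s)$, the hypotheses of Theorem \ref{T:edge} hold for a fixed $\mathcal U$, with $M=Ne^{N/\tau}H_0$. We may assume that $r\le1$ and $B_{4r}(x_0)\subset\Omega$.

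Take for $D$ the integer part of a large multiple of $K$ in \eqref{E:edge}. It follows that $\|v(t)\|_{L^\infty(B_r(x_0))}$ is observed. By \eqref{E:additive} on $B_r(x_0)$, with $f=v(t-\tau)$, and \eqref{E:closure}, so is $\|v(t)\|$. In the backward case, \eqref{E:backward} gives $\|w(t)\|\le N\|v(t)\|$, and the proof is complete.

In the forward case,
\[
\|v(t-\tfrac\tau2)\|=(v(t),v(t-\tau))^{1/2}\le e^K\|v(t)\|+e^{-K}H_0,
\]
so that $\|v(t-\frac\tau2)\|$ is observed. By Duhamel's formula,
\[
\big\|w(t)-e^{\tau\Delta/(2\s)}w(t-\tfrac\tau2)\big\|\le N\|v(t-\tfrac\tau2)\|.
\]
This, Lemma \ref{L:time} and \eqref{E:additive} with $f=w(t-\frac\tau2)$ yield
\[
\|w(t)\|\le e^{NK}\left(I+\|v(t-\tfrac\tau2)\|\right)+Ne^{-K}H_0.
\]
Hence, $\|w(t)\|$ is observed too.
\end{proof}

\begin{theorem}\label{T:telescoping}
Let $0<t_*\le T$. Let $E\subset(0,t_*)$ and $\DD\subset B\times(0,T)$ be measurable, with $|E|>0$ and $|\DD_t|\ge\mu$ for $t\in E$. Then,
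\[
H(t_*)\le e^{N\ell(|E|)}\int_E\|w(t)\|_{L^1(\DD_t)}\,dt,
\]
with $N$ independent of $t_*$, $E$ and $\DD$.
\end{theorem}

\begin{proof}
Set $I(t)=\|w(t)\|_{L^1(\DD_t)}$. Suppose that
\[
K\ge2,\qquad 0\le t'<t''\le T-1/K,\qquad |E\cap(t',t'')|\ge2/K.
\]
The set $E\cap(t'+1/K,t'')$ has measure at least $1/K$. For $t$ in it, apply \eqref{E:onetime} with $\tau=1/K$, $\omega=\DD_t$ and a large fixed multiple of $K$ in place of $K$. By Lemma \ref{L:time}, $H(t'')\le NH(t)$ and $H(t-\tau)\le NH(t')$. Averaging in $t$, we find $N_1\ge1$ such that
\begin{equation}\label{E:step}
H(t'')\le K^{N_1K}\int_{E\cap(t',t'')}I(t)\,dt+e^{-K}H(t').
\end{equation}

Put $\eta=N_1^{-1/2}$, $L_j=e^{\eta\sqrt j}$ and $K_j=L_{j+1}-L_j$, for $j\ge1$. Then $L_{j+1}\le2L_j$ and
\[
\frac{\eta L_j}{2\sqrt{j+1}}\le K_j\le\frac{\eta L_j}{\sqrt j}.
\]
Therefore,
\begin{equation}\label{E:sequence}
N_1K_j\log K_j\le L_j\qquad\text{and}\qquad m_j:=\sum_{i\ge j}\frac2{K_i}\le\frac{N\log^2L_j}{L_j}.
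\end{equation}
Let $j_0$ be the first index with $L_{j_0}\ge A\,\ell(|E|)$, where $A$ is large. Note that $\ell(|E|)\ge1/T$ and that $\log(A\,\ell(|E|))\le(3+\log A)\log(e+|E|^{-1})$. Thus, $A$ can be fixed independently of $E$ so that
\[
L_{j_0}\le2A\,\ell(|E|),\qquad m_{j_0}\le|E|/2,\qquad K_j\ge2\ \text{ for } j\ge j_0.
\]
For $j\ge j_0$, choose $t_j\in(0,t_*)$ with $|E\cap(0,t_j)|=m_j$. These times decrease,
\[
|E\cap(t_{j+1},t_j)|=2/K_j\qquad\text{and}\qquad T-t_j\ge|E|/2\ge1/K_j.
\]
Apply \eqref{E:step} with $t'=t_{j+1}$, $t''=t_j$ and $K=K_j$, and multiply by $e^{-L_j}$. By \eqref{E:sequence},
\[
e^{-L_j}H(t_j)-e^{-L_{j+1}}H(t_{j+1})\le\int_{E\cap(t_{j+1},t_j)}I(t)\,dt.
\]
Because $H$ is bounded, the sum over $j\ge j_0$ gives $H(t_{j_0})\le e^{L_{j_0}}\int_EI\,dt$. Finally, $H(t_*)\le NH(t_{j_0})$.
\end{proof}

\begin{proof}[Proof of \eqref{E:obs1} and \eqref{E:obs2}]
Countably many balls like $B$ cover $G$. Passing to subsets, we may then assume that $\omega\subset B$ and $\DD\subset B\times(0,T)$. For \eqref{E:obs1}, apply Theorem \ref{T:telescoping} to $\omega\times(0,T)$, with $\mu=|\omega|$, $t_*=t$ and $E=(0,t)$. For \eqref{E:obs2}, Fubini's theorem gives $\mu>0$ such that $E=\{t:|\DD_t|\ge\mu\}$ has positive measure, and we take $t_*=T$.
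\end{proof}

\section{Propagation of smallness across an edge}\label{S:3}

This section is devoted to Theorem \ref{T:edge}. We rely on two known results. The first is due to Vessella \cite{Vessella} (See also \cite[Theorem 4]{AEWZ}).

\begin{theorem}\label{T:Vessella}
Let $f$ verify $|\p^\alpha f|\le M|\alpha|!\,A^{|\alpha|}$ in $B_{2\rho}\subset\R^n$, for all $\alpha$, and let $\omega\subset B_\rho$ with $|\omega|\ge\mu$. Then,
\[
\|f\|_{L^\infty(B_\rho)}\le N\|f\|_{L^1(\omega)}^\theta M^{1-\theta},
\]
with $N$ and $\theta$ depending only on $n$, $\rho$, $A$ and $\mu$.
\end{theorem}

The second is the linear Cauchy-Kowalevski theorem with uniform bounds (See \cite[Theorem 9.4.5]{Hormander}).

\begin{theorem}\label{T:CK}
Let $\Sigma\subset\R^{n+1}$ be a real-analytic hypersurface through $(x_0,0)$ and let $\mathcal U$ be a polydisc about this point. There are a smaller polydisc $\mathcal U'$ and $N$ such that, for each bounded holomorphic $F$ in $\mathcal U$, the problem
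\[
\Delta U+\p_s^2U=F,\qquad U=\nabla_{x,s}U=0\ \text{ on }\Sigma,
\]
has a unique holomorphic solution in $\mathcal U'$, and $\sup_{\mathcal U'}|U|\le N\sup_{\mathcal U}|F|$.
\end{theorem}

\begin{lemma}\label{L:harmonic}
Let $G'\subset\R^n$ be open and connected, $B'\Subset G'$ a ball, $x'\in G'$ and $\rho,\mu'>0$. There are $N$, $\theta$ and a polydisc $\mathcal V$ about $(x',0)$ with the following property. If $Z$ is harmonic in $G'\times(-\rho,\rho)$, even in $s$ and has $L^2$-norm at most $1$, then $Z$ extends holomorphically to $\mathcal V$ and
\[
\sup_{\mathcal V}|Z|\le N\|Z(\cdot,0)\|_{L^1(\omega)}^\theta,\quad\text{when }\omega\subset B'\text{ and }|\omega|\ge\mu'.
\]
\end{lemma}

\begin{proof}
Let $\delta=\|Z(\cdot,0)\|_{L^1(\omega)}$. By the interior estimates for harmonic functions, $Z$ extends holomorphically, with a uniform bound, to a fixed complex neighborhood of each compact subset of $G'\times\{0\}$. Cover $B'$ with finitely many small balls, and join each of them to $x'$ by a chain of small overlapping balls in $G'$. One ball of the covering contains a fixed proportion of $\omega$. Theorem \ref{T:Vessella}, applied along its chain, gives $|Z(\cdot,0)|\le N\delta^\theta$ on a real cube centered at $x'$. The two-constants theorem, used in one variable at a time, gives a bound of the same form on a complex polydisc about $x'$. Since $Z$ is harmonic and even in $s$,
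\[
Z(x,s)=\sum_{j\ge0}\frac{s^{2j}}{(2j)!}\,(-\Delta)^jZ(x,0),
\]
and the lemma follows from Cauchy's estimates.
\end{proof}

Let now $V$, $W$ and $\omega$ be as in Theorem \ref{T:edge}. By homogeneity we take $M=1$, and we set
\[
\delta=\|W(\cdot,0)\|_{L^1(\omega)},\qquad \phi_1=y_2,\qquad \phi_2=y_2-y_1^k.
\]
Note that $\delta\le N$. For $i=1,2$, Theorem \ref{T:CK} provides $W_i$, holomorphic and bounded by $N$ in a fixed polydisc about $(x_0,0)$, with
\begin{equation}\label{E:Wi}
\Delta W_i+\p_s^2W_i=-aV,\qquad W_i=\nabla_{x,s}W_i=0\ \text{ on }\{\phi_i=0\}.
\end{equation}
By uniqueness, $W_i$ is even in $s$ and real at real points.

\begin{lemma}\label{L:difference}
The bound $|W_1-W_2|\le N\delta^\theta$ holds in a fixed polydisc about $(x_0,0)$.
\end{lemma}

\begin{proof}
Let $Q=\{|y_j|<\rho,\ j=1,\dots,n\}$ and $J=(-\rho,\rho)$. Fix $\rho<1$ so small that Definition \ref{D:edge} applies in $Q$, and \eqref{E:lifted} and \eqref{E:Wi} hold in $Q\times J$. Denote by $S_0$ and $S_1$ the intersections of $Q$ with the sets \eqref{E:sides}, in such a way that $S_0\subset G$ and $q=a$ in $S_1$. The two open faces of the edge are
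\[
F_1=Q\cap\{\phi_1=0,\ y_1<0\},\qquad F_2=Q\cap\{\phi_2=0,\ y_1>0\},
\]
and each $Q_i=S_0\cup F_i\cup S_1$ is open and connected.

The Cauchy data of $W_i$ vanish on $F_i\times J$. Hence, $(\Delta+\p_s^2)(\chi_{S_1}W_i)=-qV$ in the sense of distributions in $Q_i\times J$, and
\[
Z_i=W-\chi_{S_1}W_i
\]
is harmonic there. It is also even in $s$, and its $L^2$-norm is at most $N$.

Fix $x'\in S_0$ and $x''\in S_1$. Lemma \ref{L:harmonic}, applied to $W$ with $G'=G$, gives $|W|\le N\delta^\theta$ in a fixed neighborhood of $(x',0)$. There, $Z_i=W$. Applied to $Z_i$ with $G'=Q_i$, the same lemma gives $|Z_i|\le N\delta^\theta$ in a fixed neighborhood of $(x'',0)$. There, $W_1-W_2=Z_2-Z_1$. Finally, $W_1-W_2$ is harmonic in all of $Q\times J$, and we apply Lemma \ref{L:harmonic} to it with $G'=Q$.
\end{proof}

It remains to recover $W_1$, and with it $V$, from $W_1-W_2$. By \eqref{E:lifted} and \eqref{E:Wi},
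\begin{equation}\label{E:fourth}
\mathcal PW_1=0,\qquad\text{where}\quad \mathcal P=\left(\Delta+\s^{-1}\p_s^2\right)\frac{a(x_0)}{a}\left(\Delta+\p_s^2\right).
\end{equation}
We work in the coordinates $(y_1,y_2,y')$, with $y'=(y_3,\dots,y_n,s)$. In them, $\mathcal P=\sum_{|\beta|\le4}c_\beta\p^\beta$ has analytic coefficients.

Assign the weight $2$ to $y_1$, the weight $2k$ to $y_2$ and the weight $1$ to each variable in $y'$. Let $\mathcal H_d$ be the span of the monomials of weight $d$, with $\mathcal H_d=\{0\}$ for $d<0$. We denote by $(F)_d$ the part in $\mathcal H_d$ of the Taylor series of $F$ at the origin. Both $\phi_1$ and $\phi_2$ lie in $\mathcal H_{2k}$.

The derivative $\p^\beta$ lowers weights by a number $\langle\beta\rangle$, and $\langle\beta\rangle\le8k$ for $|\beta|\le4$. When $k=1$, equality holds exactly for the fourth order derivatives in $(y_1,y_2)$. When $k\ge2$, it holds only for $\p_2^4$. Thus, $\mathcal P=\sum_{j\ge0}\mathcal P_j$, where
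\[
\mathcal P_j=\sum_{|\beta|\le4}(c_\beta)_{j-8k+\langle\beta\rangle}\,\p^\beta\quad\text{maps}\quad\mathcal H_d\ \text{ into }\ \mathcal H_{d-8k+j}.
\]
With $g^{il}=\nabla y_i(x_0)\cdot\nabla y_l(x_0)$, the leading term is $\mathcal P_0=\mathcal L^2$, where
\[
\mathcal L=\sum_{i,l=1}^2g^{il}\p_i\p_l,\ \text{ if } k=1,\qquad\qquad \mathcal L=g^{22}\p_2^2,\ \text{ if } k\ge2.
\]

The choice of a norm on $\mathcal H_d$ matters, because a loss of $N^d$ in the inversion of $\mathcal P_0$ would be too large. Write $P\in\mathcal H_d$ as $P=\sum_\gamma P_\gamma(y_1,y_2)\,y'^\gamma$ and set $[P]=\sum_\gamma[P_\gamma]$, with $[P_\gamma]$ defined as follows.
\begin{itemize}
\item If $k\ge2$, $[P_\gamma]$ is the sum of the absolute values of the coefficients of $P_\gamma$.
\item If $k=1$, $P_\gamma$ is homogeneous in the usual sense. We fix linear coordinates in the plane in which $\mathcal L$ is the Laplacian, and $[P_\gamma]$ is the maximum of $|P_\gamma|$ over the unit circle of these coordinates.
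\end{itemize}
For $P\in\mathcal H_d$ and $P'\in\mathcal H_{d'}$,
\begin{equation}\label{E:norm}
[PP']\le[P]\,[P'],\qquad[\p_iP]\le Nd\,[P],\qquad \sup_{\Pi_\rho}|P|\le(N\rho)^d\,[P],
\end{equation}
where $\Pi_\rho$ is the real box $\{|y_1|\le\rho^2,\ |y_2|\le\rho^{2k},\ |y'_j|\le\rho\}$. When $k=1$, the second bound follows from Bernstein's inequality for trigonometric polynomials. By Cauchy's estimates, a function $F$ holomorphic in a fixed polydisc verifies
\begin{equation}\label{E:cauchy}
[(F)_d]\le N^{d+1}\sup|F|.
\end{equation}
In particular,
\begin{equation}\label{E:Pj}
[\mathcal P_jP]\le N^{j+1}(d+1)^4\,[P],\quad\text{when } P\in\mathcal H_d.
\end{equation}

\begin{lemma}\label{L:algebra}
There is $N$, independent of $d$, such that
\[
[P]\le N\left([\mathcal L^2P]+(d+1)\,[P-\widetilde P]\right),
\]
when $P,\widetilde P\in\mathcal H_d$, $\phi_1^2$ divides $P$ and $\phi_2^2$ divides $\widetilde P$.
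\end{lemma}

\begin{proof}
Since $\mathcal L$, $\phi_1$ and $\phi_2$ do not involve $y'$, we can treat each $P_\gamma$ separately. So, let $P$ and $\widetilde P$ depend only on $(y_1,y_2)$, and call $X$ the quantity in parentheses.

\emph{The case $k\ge2$.} The polynomial $p(t)=P(1,t)=\sum_{j\ge2}p_jt^j$ has the same coefficients as $P$. Clearly,
\[
\sum_{j\ge4}j\,|p_j|\le[\p_2^4P]\le NX.
\]
Because $\widetilde P(1,\cdot)$ has a double zero at $t=1$, we also have $|p(1)|+|p'(1)|\le NX$. It follows that $|p_2+p_3|+|2p_2+3p_3|\le NX$. Hence, $[P]\le NX$.

\emph{The case $k=1$.} Let $m+1$ be the usual degree of $P$ and $\widetilde P$. If $m\le2$, the map $(P,\widetilde P)\mapsto P-\widetilde P$ is injective, since $\phi_1^2\phi_2^2$ has degree four, and this suffices. Let then $m\ge3$.

Take polar coordinates $(\varrho,\vartheta)$ for the Laplacian $\mathcal L$, such that $\phi_1$ vanishes on $\vartheta=0$ and $\phi_2$ vanishes on $\vartheta=\alpha$, with $0<\alpha<\pi$. Write $P=\varrho^{m+1}p(\vartheta)$. Then $\mathcal L^2P=\varrho^{m-3}g(\vartheta)$, with
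\[
\left(\p_\vartheta^2+(m+1)^2\right)\left(\p_\vartheta^2+(m-1)^2\right)p=g,\qquad\max|g|\le X.
\]
The divisibility hypotheses and Bernstein's inequality give
\[
p(0)=p'(0)=0,\qquad |p(\alpha)|+|p'(\alpha)|\le NX.
\]
A particular solution of this ordinary differential equation is
\[
p_*=\frac{\sin((m+1)\,\cdot)}{m+1}*\frac{\sin((m-1)\,\cdot)}{m-1}*g,
\]
where $*$ is convolution over $[0,\vartheta]$. It has a double zero at $0$, and $|p_*|+|p_*'|\le NX$ on $[0,2\pi]$. The functions
\[
h_1=\sin m\vartheta\,\sin\vartheta,\qquad h_2=\sin m\vartheta\,\cos\vartheta-m\cos m\vartheta\,\sin\vartheta
\]
solve the homogeneous equation, have a double zero at $0$ and verify
\[
h_2'=(m^2-1)\,h_1,\qquad h_1h_2'-h_1'h_2=m^2\sin^2\vartheta-\sin^2m\vartheta.
\]
Therefore, $p-p_*=A_1h_1+A_2h_2$ for some numbers $A_1$ and $A_2$. Now, $|\sin m\alpha|<m\sin\alpha$ for all $m\ge2$, and the quotient of the two sides tends to zero as $m$ grows. Thus,
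\[
m^2\sin^2\alpha-\sin^2m\alpha\ge m^2/N.
\]
Cramer's rule at $\vartheta=\alpha$ gives $|A_1|\le NX$ and $|A_2|\le NX/m$. Since $|h_1|\le1$ and $|h_2|\le m+1$, we conclude that $[P]=\max|p|\le NX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:edge}]
Set $b_d=[(W_1)_d]$. By \eqref{E:Wi}, $W_i$ is the product of $\phi_i^2$ and an analytic function. As $\phi_i\in\mathcal H_{2k}$, $\phi_i^2$ divides each $(W_i)_d$. The terms of weight $d-8k$ in \eqref{E:fourth} give
\[
\mathcal L^2(W_1)_d=-\sum_{j=1}^d\mathcal P_j(W_1)_{d-j},
\]
while Lemma \ref{L:difference} and \eqref{E:cauchy} give $[(W_1)_d-(W_2)_d]\le N^{d+1}\delta^\theta$. From Lemma \ref{L:algebra} and \eqref{E:Pj}, there is $N_0\ge1$, independent of $D$, such that
\[
b_d\le N_0^{d+1}\delta^\theta+D^4\sum_{j=1}^dN_0^j\,b_{d-j},\quad\text{when } 0\le d\le D.
\]
Because $D^4\sum_{j\ge1}(3D^4)^{-j}\le\frac12$, induction on $d$ yields
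\begin{equation}\label{E:low}
b_d\le2N_0\,\delta^\theta\left(3N_0D^4\right)^d,\quad\text{when } 0\le d\le D.
\end{equation}
On the other hand, $W_1$ is bounded, and \eqref{E:cauchy} gives $b_d\le N^{d+1}$ for all $d$.

By \eqref{E:Wi}, $|V|\le N\sum_{|\beta|\le2}|\p^\beta W_1|$ near the origin. Thus, \eqref{E:norm} shows that for small $\rho$,
\[
\sup_{\Pi_\rho}|V|\le N\rho^{-4k}\sum_{d\ge0}(N\rho)^d\,b_d.
\]
Fix $\rho$ so small that the terms with $d>D$ add up to at most $Ne^{-D}$, and use \eqref{E:low} for the others. We obtain
\[
\sup_{\Pi_\rho}|V|\le D^{ND}\delta^\theta+Ne^{-D}.
\]
Finally, $D^{ND}\delta^\theta\le(e^DD^{ND})^{1/\theta}\delta+e^{-D}$, and $\Pi_\rho$ contains $B_r(x_0)\times\{0\}$ for some fixed $r>0$. This proves \eqref{E:edge}.
\end{proof}

\begin{remark}
{\it If the interface is a single analytic hypersurface, then $W_1=W_2$ and Lemma \ref{L:difference} carries no information. The next section shows that this is not a defect of the method.}
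\end{remark}

\section{Concentric balls}\label{S:4}

Here $\Omega=B_1$ and $n\ge1$. Let $\varphi(|x|)$ and $\psi(|x|)$ be the smooth radial solutions in $\R^n$ of $\Delta\varphi=-\varphi$ and $\Delta\psi=\psi$, with $\varphi(0)=\psi(0)=1$. They are the averages of $\cos(x\cdot\zeta)$ and $\cosh(x\cdot\zeta)$ over the unit vectors $\zeta$. Hence, $|\varphi|\le1$, while $\psi$ is positive and increasing.

The positive zeros $\kappa_1<\kappa_2<\cdots$ of $\varphi$ are those of the Bessel function $J_{n/2-1}$. They are simple, tend to infinity and have bounded gaps. The function $e_j(x)=\varphi(\kappa_j|x|)$ is a Dirichlet eigenfunction in $\Omega$, with eigenvalue $\lambda_j=\kappa_j^2$. Also, $\varphi\psi'-\varphi'\psi$ has opposite signs at $\kappa_i$ and $\kappa_{i+1}$, so it vanishes at some $z_i\in(\kappa_i,\kappa_{i+1})$.

\begin{lemma}\label{L:silent}
Let $i<j$, $b=z_i/\kappa_j$ and $0<R<1$. Let $F\in H_0^1(\Omega)$ solve $(\lambda_j-\Delta)F=\chi_{B_R}e_j$. Then,
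\[
\|F\|\le N\qquad\text{and}\qquad\|F\|_{L^2(\Omega\setminus B_R)}\le N|R-b|^{1/2},\qquad\text{with } N=N(n).
\]
\end{lemma}

\begin{proof}
The first bound holds because $(\lambda_j-\Delta)^{-1}$ has norm at most $1/\lambda_j$. We have $b<1$, and by the choice of $z_i$, the function
\[
F_b(x)=\frac1{2\lambda_j}\Big(\varphi(\kappa_j|x|)-\frac{\varphi(z_i)}{\psi(z_i)}\,\psi(\kappa_j|x|)\Big)\chi_{B_b}(x)
\]
is of class $C^1$. Thus, $(\lambda_j-\Delta)F_b=\chi_{B_b}e_j$ and $\|F-F_b\|\le N|R-b|^{1/2}$. The second bound follows, since $|F_b|\le\lambda_j^{-1}\chi_{B_b}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
Every point of $(0,1)$ lies within $N/\kappa_j$ of $\{z_i/\kappa_j:i<j\}$, for $j\ge2$. By Baire's theorem,
\[
\mathcal R=\bigcap_{l\ge2}\ \bigcup_{j\ge l}\ \bigcup_{i<j}\big\{R\in(0,1):|R-z_i/\kappa_j|<e^{-\lambda_j^2}\big\}
\]
is a dense $G_\delta$ set. Fix $R\in\mathcal R$, and let $j$ run through the infinitely many indices for which the above inequality holds with some $i<j$. With $F=F_j$ as in Lemma \ref{L:silent},
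\[
v_j(t)=e^{-\lambda_jt}e_j,\qquad w_j(t)=e^{-\lambda_jt}F_j-e^{-\lambda_jT}e^{(T-t)\Delta}F_j
\]
solve \eqref{E:adjoint} in the backward case, and
\begin{equation}\label{E:tiny}
\|w_j\|_{L^2(\omega\times(0,T))}\le N\big(e^{-\lambda_j^2/2}+e^{-\lambda_jT}\big)\le Ne^{-\lambda_jT}.
\end{equation}

Suppose that every $\xi\in L^2(\Omega\times(t_1,T))$, extended by zero, has an insensitizing control. By \eqref{E:duality} and \eqref{E:tiny}, $e^{\lambda_jT}\int\xi\,w_j\,dxdt$ is bounded for each such $\xi$. The Banach-Steinhaus theorem then shows that $e^{\lambda_jT}w_j$ is bounded in $L^2(\Omega\times(t_1,T))$.

However, $2\lambda_j(F_j,e_j)=\|e_j\|_{L^2(B_R)}^2\ge\kappa_j^{-n}/N$ for large $j$, because $\varphi(0)=1$. Therefore,
\[
e^{\lambda_jT}(w_j(t),e_j)=2(F_j,e_j)\sinh\left(\lambda_j(T-t)\right)
\]
tends to infinity uniformly on $(t_1,\frac12(t_1+T))$, while $\|e_j\|\le N$. This is a contradiction.
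\end{proof}

\section{Applications}\label{S:5}

We first construct the controls announced in Theorems \ref{T:1} and \ref{T:2}, which completes their proofs.

\begin{corollary}\label{C:1}
Under the hypotheses of Theorem \ref{T:1}, there is an insensitizing control $h$ with
\[
\|h\|_{L^\infty(\omega\times(0,T))}\le\int_0^Te^{N\ell(t)}\|\xi(t)\|\,dt,
\]
whenever the right-hand side is finite.
\end{corollary}

\begin{proof}
Call $A$ the right-hand side. By \eqref{E:obs1},
\[
\Big|\int_{\Omega\times(0,T)}\xi\,w\,dxdt\Big|\le A\,\|w\|_{L^1(\omega\times(0,T))}.
\]
Thus, $w|_{\omega\times(0,T)}\mapsto-\int\xi\,w\,dxdt$ is a well-defined linear form, of norm at most $A$, on a subspace of $L^1(\omega\times(0,T))$. By the Hahn-Banach theorem, it is represented by a function $h$ with $|h|\le A$. This is \eqref{E:duality}.
\end{proof}

\begin{corollary}\label{C:2}
Under the hypotheses of Theorem \ref{T:2}, for all $u_1(0),u_2(0)\in L^2(\Omega)$ there is $h$ with
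\[
\|h\|_{L^\infty(\DD)}\le N\left(\|u_1(0)\|+\|u_2(0)\|\right),
\]
such that the solution of \eqref{E:cascade} verifies $u_1(T)=u_2(T)=0$.
\end{corollary}

\begin{proof}
For $(v,w)$ in the forward case, the derivative of $\s(u_1(t),w(T-t))+(u_2(t),v(T-t))$ is $(\chi_{\DD_t}h(t),w(T-t))$. Hence, $u_1(T)=u_2(T)=0$ if and only if
\[
\int_\DD h(x,t)\,w(x,T-t)\,dxdt=-\s(u_1(0),w(T))-(u_2(0),v(T)),
\]
for all such $(v,w)$. Apply \eqref{E:obs2} to the set $\{(x,t):(x,T-t)\in\DD\}$ and argue as in Corollary \ref{C:1}.
\end{proof}

As in \cite{AEWZ}, controllability from every set of positive measure implies a bang-bang property.

\begin{corollary}\label{C:3}
For given initial data in Corollary \ref{C:2}, there is exactly one null control of minimal $L^\infty(\DD)$-norm. Its modulus is constant almost everywhere in $\DD$.
\end{corollary}

\begin{proof}
The null controls form a nonempty affine set which is weak-$*$ closed. So, there is a minimizer $h$, with norm $A$. Suppose that $|h|\le A-\e$ on a set $\DD'\subset\DD$ of positive measure, for some $\e>0$. Corollary \ref{C:2} gives a bounded null control $h'$ supported in $\DD'$. For small $\eta>0$, the null control $(1-\eta)h+\eta h'$ has norm less than $A$, which is impossible. Thus, $|h|=A$ a.e. in $\DD$. The same applies to the average of two minimizers, and so they coincide.
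\end{proof}

\section{Appendix}\label{S:6}

\begin{lemma}\label{L:examples}
Let $n\ge2$, let $\OO\Subset\Omega$ be a nonempty Lipschitz open set and let $G$ be a component of $\Omega\setminus\overline\OO$. Then $\chi_\OO$ has an edge facing $G$ in each of the following cases.
\begin{enumerate}
\item $\overline\OO$ is a finite union of $n$-simplices.
\item $n=2$, $\p\OO$ consists of finitely many regular arcs, real-analytic up to and including their endpoints, and $\p G\cap\Omega$ is not a real-analytic submanifold.
\item $\Omega=B_1$ and $\OO=\{\varrho\,\zeta:\ |\zeta|=1,\ 0\le\varrho<R+\e(\zeta_1^+)^k\}$, with $k\ge1$ an integer and $0<R<R+\e<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\Sigma=\p G\cap\Omega$ is a closed subset of $\p\OO$, and it is nonempty because $\Omega$ is connected. Near a point of $\Sigma$, $\p\OO$ is a Lipschitz graph with $\OO$ on one side. The other side is connected and meets $G$, so it lies in $G$. Hence, $\Sigma$ is a union of components of $\p\OO$, and it suffices to bring $\Sigma$ to the form $y_2=(y_1^+)^k$ near one of its points.

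(1) Triangulate $\Sigma$. Let $\Pi$ be the hyperplane spanned by one of its $(n-1)$-simplices, and let $S$ be the union of all those which lie in $\Pi$. Since $S$ is bounded, its boundary in $\Pi$ contains an $(n-2)$-simplex of the triangulation. Near a relative interior point of it, $\Sigma$ is a finite union of half-hyperplanes with a common boundary, and exactly one of them lies in $\Pi$. As $\Sigma$ is a Lipschitz graph, there are two of them. An affine change of variables takes them to $\{y_2=0,\ y_1\le0\}$ and $\{y_2=y_1\ge0\}$.

(2) Near a point where $\Sigma$ is not analytic, it is a Lipschitz graph made of two arcs, $x_2=f_\pm(x_1)$ for $\pm x_1\ge0$. The functions $f_\pm$ are analytic near $0$, agree at $0$ and are not identical. Thus, $f_+-f_-=x_1^k\,g(x_1)$ with $k\ge1$ and $g(0)\neq0$. Take $y_1=x_1$ and $y_2=(x_2-f_-(x_1))/g(x_1)$.

(3) Near $x_0=(0,R,0,\dots,0)$, take $y_1=x_1/|x|$, $y_2=(|x|-R)/\e$ and $y_j=x_j$ for $j\ge3$.
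\end{proof}

\begin{remark}
{\it Let $n\ge2$. By part (3), each ball in Theorem \ref{T:3} has perturbations, arbitrarily small in any given $C^m$-norm, to which Theorem \ref{T:1} applies with every set of positive measure $\omega\subset\Omega\setminus\overline\OO$.}
\end{remark}

\end{document}
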